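\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red,urlcolor=blue]{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\pom}{{\partial\Omega}}
\newcommand{\vphi}{{\varphi}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Rectifiability of harmonic measure: an elementary proof]{An elementary proof of the rectifiability of harmonic measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg that the harmonic measure of an arbitrary domain in $\R^{n+1}$ is rectifiable on every set of finite $\HH^n$ measure where it is absolutely continuous with respect to $\HH^n$. The proof rests on Green's identity, the differentiation of measures and a blow-up. It uses neither singular integrals nor quantitative rectifiability, and it is the same for all $n\geq1$.
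\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We give an elementary proof of the following theorem, which is the main result of \cite{AHM}.

\begin{theorem}\label{teo1}
Let $\Omega\subsetneq\R^{n+1}$, $n\geq1$, be a domain, and write $\omega$ for its harmonic measure with pole at a point $p\in\Omega$. Suppose that $E\subset\pom$ satisfies $\HH^n(E)<\infty$.
\begin{itemize}
\item[(a)] If $\omega|_E\ll\HH^n|_E$, then there are countably many Lipschitz graphs whose union contains $\omega$-almost every point of $E$.
\item[(b)] If $\HH^n|_E\ll\omega|_E$, then there are countably many Lipschitz graphs whose union contains $\HH^n$-almost every point of $E$.
\end{itemize}
\end{theorem}

Here a domain is any connected open set, bounded or not, and a Lipschitz graph is the graph of a real Lipschitz function over some hyperplane.

The theorem settled a conjecture recorded by Bishop \cite{Bi}. It is a converse to the results of F.~and M.~Riesz, Dahlberg \cite{Da}, David and Jerison \cite{DJ}, and Bishop and Jones \cite{BJ}, where absolute continuity is deduced from rectifiability and some form of connectivity.

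The proof in \cite{AHM} goes through the Riesz transform. A stopping time argument on the cubes of David and Mattila \cite{DM}, together with an estimate of Bourgain \cite{Bo}, shows that the maximal Riesz transform of $\omega$ is finite on a set of positive measure. This step needs a separate argument in the plane. The non-homogeneous $Tb$ theorem of Nazarov, Treil and Volberg \cite{NTV} then gives $L^2$ boundedness on a smaller set. Finally, rectifiability comes from the solution of the David--Semmes problem by Nazarov, Tolsa and Volberg \cite{NToV1}, \cite{NToV2}, or from the David--L\'eger theorem \cite{Le} when $n=1$. The account in the notes of Prats and Tolsa \cite{PT} is based on \cite{AHM}, and the Riesz transform keeps its central role in the recent survey \cite{To}. For Ahlfors regular boundaries, Hofmann, Le, Martell and Nystr\"om \cite{HLMN}, building on work of Lewis and Vogel \cite{LV}, proved a quantitative analogue by PDE methods. We know of no earlier proof of Theorem \ref{teo1} itself that avoids singular integrals.

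None of the results just mentioned is used below. Apart from basic facts about harmonic functions and measures, we quote only the three textbook statements in Section \ref{secstd}. The main point is the following. Let $v$ be a suitably regularized Green function. Then, for every polynomial $f$, the divergence of the vector field
\[
f(\nabla v)\,\nabla v-v\,\nabla\bigl(f(\nabla v)\bigr)
\]
is a measure, and $v\,|D^2v|^2$ is integrable. The second fact makes the blow-ups of $v$ at a typical point piecewise affine. The first one forces all of them to have the same slopes, because the slopes can be read off from Radon--Nikodym derivatives at that point. This prevents both the rotation of the blow-ups and the loss of lower density, and it yields a cone that misses the set.

Several ingredients have precedents. Green's formula was applied to a function of the gradient of the Green function by Jones and Wolff \cite{JW}. Weighted square integrals of its Hessian were related to the geometry of the boundary by Hofmann, Martell and Toro \cite{HMT} and by Azzam \cite{Az}. Blow-ups of Green functions are a standard tool, see Kenig, Preiss and Toro \cite{KPT}. The scheme of differentiating a family of divergence measures and classifying the resulting blow-ups is that of De Lellis and Otto \cite{DO} for the eikonal equation. The redistribution of mass by which we regularize the Green function appears, with a different kernel, in the work of Badger and Jain on the dimension of harmonic measure \cite[Lemma 2.3]{BaJ}. What we believe to be new is the use of the above fields to fix the slopes, and the passage from there to a cone.

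Section \ref{secnot} fixes the notation and Section \ref{secpre} contains the preliminaries. Theorem \ref{teo1} is proved in Section \ref{secproof}, and two of its consequences are recorded in Section \ref{seccor}.

\section{Some notation}\label{secnot}

The notation $a\lesssim b$ stands for $a\le Cb$. In Section \ref{secproof} the constant $C$ may depend on the objects that have been fixed, but never on a variable point, radius or index. Balls $B(x,r)$ are open and $t^+=\max(t,0)$. We write $m$ for Lebesgue measure in $\R^{n+1}$, $\HH^n$ for Hausdorff measure, and $|D^2v|^2=\sum_{i,j}(\partial_i\partial_jv)^2$. Positive measures are identified with the associated outer measures, so $E$ need not be measurable in Theorem \ref{teo1}. The upper density of a Radon measure $\nu$ is
\[
\Theta^*(\nu,x)=\limsup_{r\to0}\frac{\nu(B(x,r))}{r^n}.
\]

Let $\EE$ be the radial fundamental solution with $-\Delta\EE=\delta_0$, which is logarithmic when $n=1$. The potential of a finite measure $\nu$ with compact support is $U^\nu=\EE*\nu$.

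For bounded $\Omega$, harmonic measure is the probability measure on $\pom$ given by Perron's method. The only property of it that we need is
\begin{equation}\label{eqperron}
\int s\,d\omega\leq s(p)\qquad\text{if $s\in C(\overline\Omega)$ is superharmonic in $\Omega$.}
\end{equation}
This holds because $s$ is an upper function for its own boundary values. Applying it to $\pm s$ gives equality when $s$ is harmonic in $\Omega$.

For unbounded $\Omega$, harmonic measure is obtained by exhaustion, as in \cite{AHM} and \cite[Section 3]{HM}. That is, if $\omega_j$ is the harmonic measure with pole at $p$ of the component $\Omega_j$ of $\Omega\cap B(p,j)$ containing $p$, then
\begin{equation}\label{eqexh}
\omega(A)=\lim_{j\to\infty}\omega_j(A)\qquad\text{for every bounded Borel set $A\subset\pom$.}
\end{equation}

\section{Preliminaries}\label{secpre}

\subsection{A common form of (a) and (b)}

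We will prove the following statement, which has no hypothesis of absolute continuity.

\begin{proposition}\label{prop}
Let $\Omega$ and $\omega$ be as in Theorem \ref{teo1}, and let $E\subset\pom$ be a Borel set with $\HH^n(E)<\infty$. Then there are a countable union $\Sigma$ of Lipschitz graphs and a Borel set $N$ such that
\begin{equation}\label{eqmain}
\HH^n(N)=0\qquad\text{and}\qquad\omega\bigl(E\setminus(\Sigma\cup N)\bigr)=0.
\end{equation}
\end{proposition}

Theorem \ref{teo1} follows at once. Any $E\subset\pom$ of finite $\HH^n$ measure lies in a Borel subset of $\pom$ of finite $\HH^n$ measure, so \eqref{eqmain} holds for $E$ too. In case (a) we have $\omega(E\cap N)=0$, and thus $\omega(E\setminus\Sigma)=0$. In case (b) we have $\HH^n(E\setminus(\Sigma\cup N))=0$, and thus $\HH^n(E\setminus\Sigma)=0$.

\subsection{Three standard facts}\label{secstd}

\begin{lemma}[Densities, {\cite[Theorem 6.9]{Ma}}]\label{lemdens}
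Let $\nu$ be a Radon measure, $A$ a Borel set and $0<\lambda<\infty$. If $\Theta^*(\nu,\cdot)\le\lambda$ on $A$, then $\nu(A)\le C(n)\lambda\HH^n(A)$. If $\Theta^*(\nu,\cdot)\ge\lambda$ on $A$, then $\lambda\HH^n(A)\le C(n)\nu(A)$.
\end{lemma}

In particular, $\Theta^*(\nu,\cdot)<\infty$ holds $\HH^n$-a.e., and $\Theta^*(\nu,\cdot)>0$ holds $\nu$-a.e.\ on every Borel set of finite $\HH^n$ measure.

\begin{lemma}[Differentiation, {\cite[Theorem 2.22 and Corollary 2.23]{AFP}}]\label{lemdiff}
Let $\mu$ be a positive and $\Lambda$ a signed Radon measure in an open set, and let $g$ be the density with respect to $\mu$ of the absolutely continuous part of $\Lambda$. Then, for $\mu$-a.e.\ $x$,
\[
|\Lambda-g(x)\mu|(B(x,r))=o\bigl(\mu(B(x,r))\bigr)\qquad\text{as }r\to0.
\]
\end{lemma}

\begin{lemma}[Gradient estimate, {\cite[Theorem 3.9]{GT}}]\label{lemgrad}
If $u$ is smooth in $B=B(x,r)$, then
$|\nabla u(x)|\le C(n)\bigl(r^{-1}\sup_B|u|+r\sup_B|\Delta u|\bigr)$.
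\end{lemma}

\subsection{Potentials and the Green function}

Let $\EE_r(z)$ be the mean of $\EE$ over $\partial B(z,r)$. This is the continuous superharmonic function which equals $\EE$ outside $B(0,r)$ and is constant in $B(0,r)$. Since the radial derivative of $\EE$ is $-c_n|z|^{-n}$, Fubini's theorem gives
\begin{equation}\label{eqmean}
U^\nu(x)=\EE_r*\nu(x)+c_n\int_0^r\frac{\nu(B(x,t))}{t^n}\,dt .
\end{equation}
Note that $\EE_r*\nu(x)$ is the mean of $U^\nu$ over $\partial B(x,r)$.

For bounded $\Omega$ we define the Green function on all of $\R^{n+1}\setminus\{p\}$ by
\[
G(x)=\EE(x-p)-U^\omega(x),
\]
and for $M\geq1$ we consider the compact set
\[
K_M=\{x\in\pom:\ \omega(B(x,r))\le Mr^n\text{ for all }r>0\}.
\]
The next lemma is classical. We include the usual argument, variants of which are in \cite[Lemma 3.1]{AHM} and \cite[Proposition 2.1]{BaJ}.

\begin{lemma}\label{lemgreen}
If $\Omega$ is bounded, then $G\geq0$ everywhere and $G=0$ $\omega$-a.e.\ on $K_M$.
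\end{lemma}

\begin{proof}
Applying \eqref{eqperron} to $s=\EE_r(x-\cdot)$ and letting $r\to0$, we get $G(x)\geq0$. The measure $\nu=\omega|_{K_M}$ satisfies $\nu(B(x,t))\le M(2t)^n$ for all $x\in\R^{n+1}$ and $t>0$. By \eqref{eqmean}, $U^\nu$ is a uniform limit of continuous functions. It is also harmonic in $\Omega$, so Fubini's theorem and \eqref{eqperron} give
$\int G\,d\nu=U^\nu(p)-\int U^\nu\,d\omega=0$.
\end{proof}

\subsection{Cones and Lipschitz graphs}

We say that $x\in F\subset\R^{n+1}$ is a \emph{cone point} of $F$ if there are a unit vector $e$ and numbers $\kappa,r_0>0$ such that
\[
\dist(x+re,F)\geq\kappa r\qquad\text{for }0<r<r_0.
\]
The following is also well known, compare \cite[Lemma 15.13]{Ma}.

\begin{lemma}\label{lemcone}
The cone points of a set $F$ can be covered by countably many Lipschitz graphs.
\end{lemma}

\begin{proof}
After decreasing $\kappa$ and $r_0$, we may take them rational and take $e$ in a fixed countable dense subset of the sphere. So it suffices to consider a set $A$ of cone points which share $e,\kappa,r_0$ and has diameter less than $r_0$. If $x,y\in A$ and $t=(y-x)\cdot e>0$, then $|y-x-te|\geq\dist(x+te,F)\geq\kappa t$. Thus $A$ is the graph of a $\kappa^{-1}$-Lipschitz function on a subset of $e^\perp$, and this function has a Lipschitz extension to $e^\perp$.
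\end{proof}

\section{The proof of Theorem \ref{teo1}}\label{secproof}

\subsection{The strategy}

We have to prove Proposition \ref{prop}. First we reduce to a compact set $F$ on which $G$ vanishes and $\omega$ has $n$-dimensional growth. Next we smooth out the part of $\omega$ that lies off $F$. This replaces $G$ by a Lipschitz function $v\geq 0$ which vanishes on $F$, and after this the domain plays no further role. The Key Lemma provides the measures which control the blow-ups of $v$. From these we deduce that, for $\omega$-a.e.\ $x\in F$, the function $v$ grows linearly along some ray from $x$. As $v\lesssim\dist(\cdot,F)$, such an $x$ is a cone point of $F$.

\subsection{Reduction to a compact set in a bounded domain}

Suppose that Proposition \ref{prop} holds for bounded domains. Given an unbounded $\Omega$, apply it to $\Omega_j$ and $E\cap\partial\Omega_j$, and let $\Sigma$ and $N$ be the unions over $j$ of the resulting sets. Then $E\setminus(\Sigma\cup N)$ is null for every $\omega_j$, and hence for $\omega$ by \eqref{eqexh}.

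So let $\Omega$ be bounded, and put $N=\{x:\Theta^*(\omega,x)=\infty\}$. By Lemma \ref{lemdens}, $\HH^n(N)=0$. Moreover, $\pom\setminus N$ is the union of the sets $K_M$, $M=1,2,\dots$ By Lemma \ref{lemgreen} and the inner regularity of $\omega$, we can cover $\omega$-almost all of $E\setminus N$ by countably many nonempty compact sets $F\subset E$, each of which satisfies, for some $M$,
\begin{equation}\label{eqF}
\HH^n(F)<\infty,\qquad F\subset K_M,\qquad G=0\text{ on }F.
\end{equation}
Fix such a set $F$ and write $d(x)=\dist(x,F)$. Note that $m(F)=0$. By Lemma \ref{lemcone}, it is enough to show that \emph{$\omega$-almost every point of $F$ is a cone point of $F$.}

\subsection{The regularized Green function}

Let $\phi\geq0$ be a smooth radial function with integral $1$ and compact support in $B(0,1/2)$, and let $\phi_t=t^{-n-1}\phi(\cdot/t)$. We spread the mass of $\omega$ at each point $y\notin F$ over the ball $B(y,d(y)/2)$. That is, we set
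\[
h(x)=\int_{\pom\setminus F}\phi_{d(y)}(x-y)\,d\omega(y),\qquad
\mu=\omega|_F+h\,m,\qquad v=\EE(\cdot-p)-U^\mu .
\]
Then $\mu$ is a probability measure with compact support, $\mu|_F=\omega|_F$, and $\Delta v=\mu$ away from $p$.

\begin{lemma}\label{lemv}
The function $h$ is smooth off $F$, and
\begin{gather}
\int_{\R^{n+1}\setminus F}\bigl(h+d\,|\nabla h|\bigr)\,dm<\infty,\label{eqh}\\
\mu(B(x,r))\lesssim r^n\qquad\text{for }x\in F,\ r>0.\label{eqgrowth}
\end{gather}
Further, there is an open set $V\supset F$, with $p\notin V$, such that $v$ is smooth in $V\setminus F$ and
\begin{equation}\label{eqv}
0\le v\lesssim d\ \text{ in }V,\qquad |\nabla v|+d\,|D^2v|\lesssim1\ \text{ in }V\setminus F.
\end{equation}
In particular, $v$ is Lipschitz in every ball contained in $V$.
\end{lemma}

\begin{proof}
If $|x-y|<d(y)/2$, then $d(y)/2<d(x)<3d(y)/2$, and so $y\in B(x,d(x))$. This ball lies in a ball of radius $2d(x)$ centered on $F\subset K_M$. Hence $h$ is smooth off $F$, and there
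\begin{equation}\label{eqh2}
h(x)+d(x)|\nabla h(x)|\lesssim\frac{\omega(B(x,d(x)))}{d(x)^{n+1}}\lesssim\frac1{d(x)}.
\end{equation}
The comparability of $d(x)$ and $d(y)$ also gives \eqref{eqh}, by Fubini's theorem, since $\int(\phi_t+t|\nabla\phi_t|)\,dm$ does not depend on $t$.

If $x\in F$ and $B(y,d(y)/2)$ meets $B(x,r)$, then $|y-x|<r+|y-x|/2$, that is, $y\in B(x,2r)$. Thus $\mu(B(x,r))\le\omega(B(x,2r))$, which proves \eqref{eqgrowth}.

By the mean value property, $\EE*\phi_t\le\EE$, with equality outside $B(0,t/2)$. Therefore $U^\mu\le U^\omega$ everywhere, with equality on $F$. By Lemma \ref{lemgreen} and \eqref{eqF}, it follows that $v\geq0$ and that $v=0$ on $F$. Now let $x\in F$ and $r<\dist(p,F)$. By \eqref{eqmean} and \eqref{eqgrowth}, the mean of $v$ over $\partial B(x,r)$ equals
\[
v(x)+c_n\int_0^r\frac{\mu(B(x,t))}{t^n}\,dt\lesssim r .
\]
Since $v$ is nonnegative and subharmonic in $B(x,r)$, we deduce that $v\lesssim r$ in $B(x,r/2)$. So $v\lesssim d$ near $F$.

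Off $F\cup\{p\}$ we have $\Delta v=h$, so $v$ is smooth there. Lemma \ref{lemgrad} in the balls $B(x,d(x)/2)$, together with \eqref{eqh2}, gives $|\nabla v|\lesssim1$ near $F$. The same lemma, applied to the functions $\partial_iv$, then gives $|D^2v|\lesssim1/d$ in a smaller neighborhood $V$ of $F$.
\end{proof}

\subsection{The key lemma about functions of the gradient}

For a real polynomial $f$ on $\R^{n+1}$, consider in $V\setminus F$ the vector field
\[
X_f=f(\nabla v)\,\nabla v-v\,\nabla\bigl(f(\nabla v)\bigr).
\]
By \eqref{eqv} it is bounded, and we regard it as an element of $L^\infty(V)$.

\begin{lemma}[Key Lemma]\label{lemkey}
The function $v\,|D^2v|^2$, defined off $F$, belongs to $L^1_{\rm loc}(V)$. For every polynomial $f$, the distributional divergence of $X_f$ in $V$ is a signed Radon measure $\Lambda_f$.
\end{lemma}

\begin{proof}
Write $f_i$ and $f_{ij}$ for the partial derivatives of $f$ evaluated at $\nabla v$. In $V\setminus F$ the classical divergence of $X_f$ is
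\begin{equation}\label{eqdiv}
\begin{split}
b_f&:=f(\nabla v)\,\Delta v-v\,\Delta\bigl(f(\nabla v)\bigr)\\
&\phantom{:}=f(\nabla v)\,h-v\sum_if_i\,\partial_ih-v\sum_{i,j}f_{ij}\,\nabla\partial_iv\cdot\nabla\partial_jv .
\end{split}
\end{equation}
The first two terms in the last line are integrable in $V$, by \eqref{eqh} and \eqref{eqv}.

To cross $F$ we use the cutoff functions familiar from removability theorems. Given $k\geq1$, cover $F$ by finitely many balls $B(x_i,r_i)$ with $x_i\in F$, $r_i<1/k$ and $\sum_ir_i^n\lesssim\HH^n(F)+1$. Fix a smooth $\eta:\R^{n+1}\to[0,1]$ with $\eta=0$ in $B(0,1)$ and $\eta=1$ outside $B(0,2)$, and set $\eta_k=\prod_i\eta((\cdot-x_i)/r_i)$. Then $\eta_k$ vanishes near $F$, $\eta_k\to1$ pointwise off $F$, and $\int|\nabla\eta_k|\,dm\lesssim\sum_ir_i^n\lesssim1$. For $\vphi\in C_c^\infty(V)$, integration by parts gives
\begin{equation}\label{eqparts}
\Bigl|\int\eta_k\,X_f\cdot\nabla\vphi\,dm+\int\eta_k\,\vphi\,b_f\,dm\Bigr|
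=\Bigl|\int\vphi\,X_f\cdot\nabla\eta_k\,dm\Bigr|\lesssim\|\vphi\|_\infty .
\end{equation}

Take first $f(q)=|q|^2$ and $\vphi\geq0$. The last term in \eqref{eqdiv} is then $-2v|D^2v|^2$, so \eqref{eqparts} shows that $\int\eta_k\vphi\,v|D^2v|^2\,dm$ is bounded uniformly in $k$. Fatou's lemma gives the first assertion.

By \eqref{eqdiv}, we now know that $b_f\in L^1_{\rm loc}(V)$ for every $f$. Letting $k\to\infty$ in \eqref{eqparts}, we obtain $|\int X_f\cdot\nabla\vphi\,dm|\le C(f,K)\|\vphi\|_\infty$ whenever $\vphi$ is supported in a compact set $K\subset V$. The second assertion follows from the Riesz representation theorem.
\end{proof}

\subsection{The good points and their blow-ups}

We call $x\in F$ \emph{good} if $\Theta^*(\mu,x)>0$, if
\begin{equation}\label{eqg1}
\int_{B(x,r)}v\,|D^2v|^2\,dm=o(r^n)\qquad\text{as }r\to0,
\end{equation}
and if for every polynomial $f$ there is a number $g_f$ such that
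\begin{equation}\label{eqg2}
|\Lambda_f-g_f\,\mu|(B(x,r))=o(r^n)\qquad\text{as }r\to0.
\end{equation}

Almost every point of $F$ is good, with respect to $\mu|_F=\omega|_F$. Indeed, the condition on the density follows from Lemma \ref{lemdens}, because $\HH^n(F)<\infty$. The other two follow from the Key Lemma, Lemma \ref{lemdiff} and \eqref{eqgrowth}. For \eqref{eqg1}, observe that the measure $v|D^2v|^2\,m$ gives no mass to $F$, so its density with respect to $\mu$ vanishes $\mu$-a.e.\ on $F$. For \eqref{eqg2}, it suffices to consider the countably many monomials, since $\Lambda_f$ is linear in $f$.

From now on we fix a good point $x$, and we set
\[
v_r(y)=\frac{v(x+ry)}r .
\]
A \emph{blow-up} is a locally uniform limit in $\R^{n+1}$ of a sequence $v_{r_k}$ with $r_k\to0$. The functions $v_r$ vanish at $0$ and are uniformly Lipschitz in balls that exhaust $\R^{n+1}$ as $r\to 0$. So every sequence $r_k\to0$ has a subsequence which gives a blow-up. Each blow-up is nonnegative, Lipschitz and subharmonic, and it vanishes at $0$. Moreover,
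\begin{equation}\label{eqscale}
\Delta v_r(B(0,R))=r^{-n}\mu(B(x,Rr)).
\end{equation}
As $\Theta^*(\mu,x)>0$, some blow-up has nonzero Laplacian. Thus \emph{there is a nonzero blow-up}.

\begin{lemma}\label{lemblow}
Let $w=\lim_k v_{r_k}$ be a nonzero blow-up. Then $\nabla v_{r_k}\to\nabla w$ locally uniformly in $\{w>0\}$, and
\[
w=\sum_i\ell_i^+,
\]
where the $\ell_i$ are one or two nonconstant affine functions with $\ell_i(0)\le0$ and with disjoint half-spaces $\{\ell_i>0\}$. Further, for every polynomial $f$,
\begin{equation}\label{eqslopes}
\sum_if(\nabla\ell_i)\,\Delta\ell_i^+=g_f\,\Delta w .
\end{equation}
\end{lemma}

\begin{proof}
Write $w_k=v_{r_k}$. Rescaling \eqref{eqv} and \eqref{eqg1}, we find that in every ball $B(0,R)$
\begin{equation}\label{eqwk}
w_k|D^2w_k|\lesssim1\ \text{ where }w_k>0,\qquad\int_{B(0,R)}w_k|D^2w_k|^2\,dm\to0 .
\end{equation}
So on compact subsets of $\{w>0\}$ the Hessians $D^2w_k$ are bounded and tend to $0$ in $L^2$. This gives the locally uniform convergence of the gradients. It also shows that in each component $W$ of $\{w>0\}$, $w$ agrees with an affine function $\ell$. Since $0\notin W$, the boundary $\partial W$ is nonempty, and $\ell=w=0$ on it. Thus $\ell$ is nonconstant, and $W$ is both open and relatively closed in the half-space $\{\ell>0\}$. Hence $W=\{\ell>0\}$ and $\ell(0)\le0$. There is room for at most two disjoint half-spaces.

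Next, $\nabla w_k\to\nabla w$ in $L^2_{\rm loc}(\R^{n+1})$. Indeed, for $z_k=w_k-w$ and $0\le\psi\in C_c^\infty(\R^{n+1})$,
\[
\int\psi\,|\nabla z_k|^2\,dm=-\int z_k\,\nabla z_k\cdot\nabla\psi\,dm-\int\psi\,z_k\,d(\Delta z_k)\to0,
\]
because $z_k\to0$ locally uniformly, the gradients $\nabla z_k$ are bounded, and the measures $\Delta z_k$ have locally bounded mass by \eqref{eqscale} and \eqref{eqgrowth}. Also $w_k|D^2w_k|\to0$ in $L^2_{\rm loc}$, by \eqref{eqwk}. Therefore the vector fields
\[
Y_k=(X_f-g_f\nabla v)(x+r_k\,\cdot)=\bigl(f(\nabla w_k)-g_f\bigr)\nabla w_k-w_k\nabla\bigl(f(\nabla w_k)\bigr)
\]
converge in $L^1_{\rm loc}$ to
\[
Y=\bigl(f(\nabla w)-g_f\bigr)\nabla w=\sum_if(\nabla\ell_i)\,\nabla\ell_i^+-g_f\nabla w .
\]
On the other hand, by \eqref{eqg2},
\[
|\dv Y_k|(B(0,R))=r_k^{-n}\,|\Lambda_f-g_f\mu|(B(x,Rr_k))\to0
\]
for every $R$. So $\dv Y=0$, which is \eqref{eqslopes}.
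\end{proof}

We call the vectors $\nabla\ell_i$ the \emph{slopes} of $w$.

\begin{lemma}\label{lemslopes}
There is a finite set $P\subset\R^{n+1}$ which contains the slopes of all the nonzero blow-ups.
\end{lemma}

\begin{proof}
Let $P$ be the set of slopes of one nonzero blow-up $w_0$, and take
\[
f(q)=\prod_{a\in P}|q-a|^2 .
\]
For $w_0$, the identity \eqref{eqslopes} reads $0=g_f\Delta w_0$, so $g_f=0$. For any other nonzero blow-up it then reads $\sum_if(\nabla\ell_i)\Delta\ell_i^+=0$. Since $f\geq0$ and each $\Delta\ell_i^+$ is a nonzero positive measure, we get $f(\nabla\ell_i)=0$ for every $i$. That is, $\nabla\ell_i\in P$.
\end{proof}

\subsection{The end of the proof of Theorem \ref{teo1}}

It remains to show that the good point $x$ is a cone point of $F$. Since there is a nonzero blow-up, there is a unit vector $e$ such that the continuous function
\[
H(r)=\frac{v(x+re)}r=v_r(e)
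\]
satisfies $\limsup_{r\to0}H(r)>0$. Choose a number $c$ with
\[
0<c<\limsup_{r\to0}H(r)\qquad\text{and}\qquad c\neq a\cdot e\ \text{ for all }a\in P.
\]
Where $H$ is positive it is smooth, with $rH'(r)=\nabla v_r(e)\cdot e-v_r(e)$. We claim that there is $r_0>0$ such that
\begin{equation}\label{eqcross}
H'(r)>0\qquad\text{whenever }0<r<r_0\text{ and }H(r)=c.
\end{equation}

Otherwise there are $r_k\to0$ with $H(r_k)=c$ and $H'(r_k)\le0$, and we may assume that $v_{r_k}$ converges to a blow-up $w$. Then $w(e)=c>0$. By Lemma \ref{lemblow}, near $e$ the function $w$ equals an affine function $\ell$ with $\ell(0)\le0$, and
\[
0\geq\lim_{k\to\infty}r_kH'(r_k)=\nabla\ell\cdot e-\ell(e)=-\ell(0)\geq0 .
\]
So $\nabla\ell\cdot e=\ell(e)=c$. But $\nabla\ell\in P$ by Lemma \ref{lemslopes}, which contradicts the choice of $c$. This proves \eqref{eqcross}.

If $H(t)>c$ for some $t<r_0$, then $H>c$ on all of $[t,r_0)$, since at a first return to the level $c$ we would have $H'\le0$. By the choice of $c$, there are arbitrarily small such $t$. Hence $H>c$ on $(0,r_0)$, and \eqref{eqv} gives
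\[
\dist(x+re,F)\gtrsim v(x+re)>c\,r\qquad\text{for all small }r>0.
\]
Thus every good point is a cone point of $F$. This completes the proof of Proposition \ref{prop}, and hence of Theorem \ref{teo1}. \qed

\section{Two corollaries}\label{seccor}

We finish with two familiar reformulations of Theorem \ref{teo1}. In both, $\Omega\subsetneq\R^{n+1}$ is any domain.

\begin{corollary}
Suppose that $E\subset\pom$ has finite $\HH^n$ measure and meets every Lipschitz graph in an $\HH^n$-null set. Then $\omega|_E$ is carried by an $\HH^n$-null set.
\end{corollary}

By \eqref{eqmain}, the set $E\cap(\Sigma\cup N)$ has the required properties.

\begin{corollary}
The set $S=\{x\in\pom:0<\Theta^*(\omega,x)<\infty\}$ can be covered by countably many Lipschitz graphs and a set which is null for both $\omega$ and $\HH^n$.
\end{corollary}

Indeed, by Lemma \ref{lemdens}, $S$ is a countable union of Borel sets of finite $\HH^n$ measure on which $\omega$ and $\HH^n$ are mutually absolutely continuous. Theorem \ref{teo1} applies to each of them.

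\end{document}
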